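\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{la}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{proviso}[thm]{Proviso}

\newcommand{\AC}{\mathit{AC}^0}
\newcommand{\SAC}{\mathit{SAC}^0}
\newcommand{\PMM}{\textup{\textsc{pmm}}}
\newcommand{\SPMM}{\textup{\textsc{sub-pmm}}}
\newcommand{\BMM}{\textup{\textsc{bmm}}}
\newcommand{\mc}{\mathcal}
\newcommand{\Sens}{\mathsf{Sens}}
\newcommand{\hid}{\mathrm{hid}}
\newcommand{\Ex}{\mathbb{E}}

\title{Tight Formula Size-Depth Tradeoffs for\\ Iterated Permutation Matrix Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\emph{Iterated Permutation Matrix Multiplication} asks for one entry of a product of $k$ permutation matrices of order $n$. It has $\AC$ formulas of depth $d+1$ and size $n^{O(dk^{1/d})}$. For non-monotone formulas, Rossman (2024) proved a lower bound of $n^{\Omega(dk^{1/2d})}$ when $k\le\log^* n$ and the inputs may be sub-permutation matrices. We close the gap by proving the lower bound $n^{\Omega(dk^{1/d})}$, with an absolute constant in the exponent and already for permutation matrices,
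\begin{itemize}
\item for all $k\le\log\log n$ and $d\le\log k$, and
\item for all $k$ and $d\le c\log k$ with $(k\log n)^d\le n^c$, where $c>0$ is a constant.
\end{itemize}
At each fixed depth, the second range reaches $k=n^{\Omega(1)}$. A tight $n^{\Omega(k^{1/d})}$ bound for circuits of depth $d+1$ follows.
\end{abstract}

\tableofcontents

\section{Introduction}

Multiplying permutations is complete for logarithmic space \cite{CM87}, so its formula size decides whether $\mathit{NC}^1$ contains $L$. This paper determines, up to a constant factor in the exponent, how that size depends on depth when the number of permutations is small compared with their order.

\S\ref{sec:problems} defines the problems and \S\ref{sec:known} recalls the known bounds. Our results are in \S\ref{sec:results}, earlier work is discussed in \S\ref{sec:related}, and \S\ref{sec:outline} describes the remaining sections.

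\subsection{Iterated matrix multiplication problems}\label{sec:problems}

The function $\BMM_{n,k}$ returns the $(1,1)$ entry of the Boolean product of $k$ matrices in $\{0,1\}^{n\times n}$. We obtain $\SPMM_{n,k}$ by promising that each row and column has at most one $1$, and $\PMM_{n,k}$ by promising that each has exactly one. A lower bound for $\PMM_{n,k}$ therefore applies to all three problems.

\subsection{Known upper and lower bounds}\label{sec:known}

Divide and conquer gives the following upper bound.

\begin{prop}[see \cite{Ros24}]\label{prop:upper}
If $k^{1/d}$ is an integer, then $\SPMM_{n,k}$ has monotone $\AC$ formulas of depth $d+1$ and size $kn^{dk^{1/d}}$.
\end{prop}

The best lower bounds for non-monotone formulas come from Rossman's Pathset Framework.

\begin{thm}[Rossman \cite{Ros18a,Ros24}]\label{thm:old}\
\begin{enumerate}[\quad\normalfont(a)]
\item For $k\le\log\log n$, formulas of depth $\log n/(\log\log n)^{O(1)}$ solving $\PMM_{n,k}$ have size $n^{\Omega(\log k)}$.
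\item For $k\le\log^* n$ and $d\le\log k$, formulas of depth $d+1$ solving $\SPMM_{n,k}$ have size $n^{\Omega(dk^{1/2d})}$.
\end{enumerate}
\end{thm}

For $\PMM_{n,k}$, the exponent in (b) weakens to $dk^{1/(2d+O(1))}$. The optimal exponent $dk^{1/d}$ is stated in \cite{Ros24} only for monotone formulas. The loss in (b) comes from a combinatorial tradeoff for join trees which that paper shows to be tight, so it cannot be removed by improving that tradeoff.

\subsection{Our tradeoff for $\AC$ formulas}\label{sec:results}

\begin{thm}[Size-depth tradeoff for $\PMM_{n,k}$]\label{thm:main}
There is a constant $c>0$ with the following property. If $n\ge2$, $k,d\ge1$ and $(k\log n)^d\le n^c$, then every $\AC$ formula of depth $d+1$ solving $\PMM_{n,k}$ has size at least
\[
n^{\,d(ck^{1/d}-2)}.
\]
\end{thm}

\begin{cor}\label{cor:main}
The minimum size of a depth $d+1$ formula for $\PMM_{n,k}$, and also for $\SPMM_{n,k}$, is $n^{\Theta(dk^{1/d})}$ in each of the following ranges:
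\begin{enumerate}[\quad\normalfont(I)]
\item $(k\log n)^d\le n^c$ and $d\le c\log k$;
\item $k\le\log\log n$ and $d\le\log k$.
\end{enumerate}
The implied constants are absolute.
\end{cor}

\paragraph{Tradeoff for circuits.} A circuit with $s$ wires and depth $d+1$ unfolds into a formula of size at most $s^{d+1}$. In both ranges, such circuits therefore need $n^{\Omega(k^{1/d})}$ wires. The circuit version of Proposition~\ref{prop:upper} matches this.

\paragraph{The range of $k$.} Range (I) allows $k=n^{\Omega(1)}$ when $d$ is fixed. It allows every $d\le c\log k$ when $k\le 2^{c'\sqrt{\log n}}$ for a small constant $c'$. Depths between $c\log k$ and $\log k$ are covered in (II) by Theorem~\ref{thm:old}(a), and we prove nothing new for them.

\paragraph{$\SAC$ formulas.} A formula of $\bigwedge$-depth $d$ has depth at most $2d+1$ once adjacent gates of the same type are merged. Corollary~\ref{cor:main}, applied with $2d$, thus gives it size $n^{\Omega(dk^{1/2d})}$. This extends the non-monotone $\SAC$ bound of \cite{Ros24} to larger $k$ and unrestricted $\bigwedge$-fan-in, but it does not improve that bound's exponent.

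\subsection{Related work}\label{sec:related}

\subsubsection{Previous lower bounds}

Beame, Impagliazzo and Pitassi \cite{BIP98} proved a circuit lower bound of $n^{k^{\exp(-O(d))}}$ for $\PMM_{n,k}$ when $k\le\log n$. Chen, Oliveira, Servedio and Tan \cite{COST16} proved that circuits of depth $d+1$ for distance-$k$ connectivity have size $n^{\Omega(k^{1/(d+1)}/d)}$ when $k\le n^{1/5}$. Their hard instances are not permutations. Since $\PMM_{n,k}$ is a special case of distance-$k$ connectivity on $(k+1)n$ vertices, our circuit bound improves theirs within our smaller range of $k$.

\subsubsection{Restricted and algebraic models}

He and Rossman \cite{HR23} obtained a sharp tradeoff for formulas that are invariant under relabeling the intermediate layers. D\"orfler and Rogovskyy \cite{DR26} recently proved a bound of the same shape for monotone algebraic formulas computing iterated matrix multiplication. Our formulas need be neither invariant nor monotone.

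\subsubsection{Sources of the method}

We follow \cite{Ros08,Ros18a} in studying each subformula along a randomly placed path, with the switching lemma serving only to bound sensitivity. A potential of the form $d\Lambda^{1/d}$, and the way it is balanced in the induction, come from \cite{Ros18b,Ros24}. That a sparse random set of coordinates usually leaves a satisfied child satisfied is an idea from top-down lower bounds for parity \cite{HJP95,PPZ99,MW19}, which Korten \cite{Kor26} recently extended to all depths.

The new part is Lemma~\ref{la:hiding} and its use in \S\ref{sec:proof}. It gains a factor $n^{-\Omega(1)}$ for each of many sensitive places on the path. The gain survives conditioning on an event about a child, so gains from different depths multiply. We do not use join trees or pathset complexity.

\subsection{Outline of the paper}\label{sec:outline}

\S\ref{sec:prelim} introduces local modifications of a random input, called switches, and arrangements of switches, called frames. \S\ref{sec:frames} states our technical result, a bound on the probability that a formula is sensitive to many switches of a frame. \S\ref{sec:lemmas} proves two probabilistic lemmas, and \S\ref{sec:proof} uses them to prove that result. \S\ref{sec:formulas} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

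\section{Preliminaries}\label{sec:prelim}

Logarithms are binary unless written $\ln$.

\begin{proviso}\label{proviso}
In \S\ref{sec:prelim}--\ref{sec:proof}, $n$ exceeds a sufficiently large absolute constant and $(k\log n)^d\le n^{10^{-5}}$. We put $m=\lceil n^{1/100}\rceil$ and $M=m+1$. In particular, $k^{180d}\le m$.
\end{proviso}

\subsection{$\AC$ formulas}

Formulas have $\bigwedge$ and $\bigvee$ gates of unbounded fan-in. \emph{Size} counts leaves labeled by literals, and \emph{depth} counts gates on a longest branch. A formula is \emph{alternating} if it has no constants, no gate of fan-in one, and no gate feeding a gate of the same type. Every non-constant formula can be made alternating without increasing its size or depth. The \emph{controlling value} of $\bigvee$ is $1$, and that of $\bigwedge$ is $0$.

We use two classical results.
\begin{itemize}
\item \emph{Iterated switching lemma} \cite{Has86,LMN93}. There is a constant $C_0$ such that the following holds for every formula of depth $\Delta$ and size $S$ and every $h\ge1$. Leave each variable free independently with probability $p=(C_0h)^{-\Delta}$, and fix the others uniformly. Then the restricted formula has decision-tree depth at least $h$ with probability at most $S2^{-h}$.
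\item \emph{Approximate majority} \cite{Ajt83}. For every $N$ there is a depth-$3$ formula $\mathrm{AMaj}$ of size $N^{O(1)}$ on $N$ bits that accepts all strings of weight at least $2N/3$ and rejects all strings of weight at most $N/3$.
\end{itemize}

Call a formula \emph{small} if it has depth at most $d+3$ and size at most $n^{C_1k}$. Here $C_1$ is an absolute constant, large enough for the formulas defined in \S\ref{sec:robust}.

\begin{la}\label{la:tail}
At a uniformly random point of its Boolean cube, a small formula has at least $n^{1/10}$ sensitive coordinates with probability at most $n^{-6k}$.
\end{la}

\begin{proof}
Choose $h=O(k\log n)$ with $2S2^{-h}\le n^{-6k}$. Then $4h/p=O(k\log n)^{d+4}\le n^{1/10}$. Generate the restriction from a uniform point and an independent set of free variables. If the point has at least $4h/p$ sensitive coordinates, then by Chebyshev's inequality at least $h$ of them are free with probability at least $1/2$. In that case the restricted formula has decision-tree depth at least $h$.
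\end{proof}

\subsection{Lanes and wirings}

Let $S_n$ be the group of permutations of $\{0,\dots,n-1\}$. We view $x\in S_n^k$ as a graph with \emph{levels} $0,\dots,k$, each of $n$ vertices. Its \emph{layer} $l$ joins vertex $u$ of level $l-1$ to vertex $x_l(u)$ of level $l$. The graph consists of $n$ paths, called \emph{lanes}. The variables of a formula are the indicators of $x_l(u)=v$.

Our probability space is a uniformly random $\omega=(\omega_0,\dots,\omega_k)\in S_n^{k+1}$. A \emph{wiring} is a fixed $w\in S_n^k$, whose vertex names we call \emph{labels}. It defines the random input
\[
w^\omega=(\omega_lw_l\omega_{l-1}^{-1})_{l=1}^k ,
\]
and we write $F[w]$ for $F(w^\omega)$. The \emph{placement} of a vertex or lane of $w$ is its image under $\omega$.

\begin{obs}\label{obs:uniform}
The input $w^\omega$ is uniform in $S_n^k$. Given this input, the placements form a uniformly random bijection from the lanes of $w$ to the lanes of $w^\omega$.
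\end{obs}

Indeed, $\omega$ and the pair consisting of this input and this bijection determine each other.

For a set $V$ of lanes of $w$, a \emph{rewiring of $V$} is a wiring $w'$ that retains every lane of $w$ outside $V$. The input $(w')^\omega$ is determined by $w^\omega$ and the placements of the lanes in $V$.

\subsection{Switches}

A \emph{switch} is a pair $e=(l,l')$ of layers with $l<l'$. These layers are its \emph{endpoints}, the interval $[l,l']$ is its \emph{span}, and levels $l,\dots,l'-1$ are \emph{inside} it.

Each switch receives $m$ \emph{private} nonzero labels, which no other switch shares: a label $z_e$ and a set $U_e$ of $m-1$ further labels. Private labels and the label $0$ are \emph{reserved}. There are at most $k^2m\le n/4$ reserved labels.

\begin{df}[Settings]
A switch $e=(l,l')$ has $M$ \emph{settings}, each a permutation $a$ of the labels:
\begin{itemize}
\item \emph{selecting $0$}, the identity;
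\item \emph{selecting $u\in U_e$}, the cycle $0\mapsto u\mapsto z_e\mapsto0$;
\item \emph{hiding}, the transposition of $0$ and $z_e$.
\end{itemize}
Applying setting $a$ to a wiring puts $w_l=a$ and $w_{l'}=a^{-1}$. The result is written $w\cdot e^a$.
\end{df}

From now on, wirings that we name are obtained from the identity by setting switches with pairwise distinct endpoints. If $y$ assigns settings to several further switches, we write $w\cdot y$ for the result. For a set $D$ of switches, $D^{\hid}$ hides all of them, and a \emph{selection on $D$} assigns a selecting setting to each.

The \emph{ports} of $e=(l,l')$ are the vertices at levels $l$ and $l'$ whose label is $0$ or is private to $e$. For an arbitrary input $x$, define $x\cdot e^a$ by replacing
\[
x_l\ \text{ with }\ \omega_la\omega_l^{-1}x_l
\qquad\text{and}\qquad
x_{l'}\ \text{ with }\ \omega_{l'}a^{-1}\omega_{l'}^{-1}x_{l'} .
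\]
Then $w^\omega\cdot e^a=(w\cdot e^a)^\omega$. Moreover, $x\mapsto F(x\cdot e^a)$ is computed by $F$ with its variables renamed, and the renaming depends only on the placements of the ports of $e$.

\subsection{Frames}

\begin{df}[Frame]\label{df:frame}
A \emph{frame} $\Phi=(w,P,\mc E,\Lambda)$ consists of a wiring $w$ obtained by setting a specified set $A$ of switches, two further sets $P,\mc E$ of switches, and an integer $\Lambda\ge2$. We require that:
\begin{enumerate}[\quad(i)]
\item $A,P,\mc E$ are disjoint, and all their switches have pairwise distinct endpoints;
\item for each endpoint $l$ of each $e\in\mc E$, the interval $[l-\Lambda,l+\Lambda]$ lies in $[1,k]$ and contains neither the other endpoint of $e$ nor an endpoint of a switch in $A\cup P$.
\end{enumerate}
A switch $f\in P$ is \emph{isolated} if there is a switch $\kappa\in A$, hidden in $w$, whose span contains both endpoints of $f$ and no endpoint of any switch in $A\cup P\cup\mc E$ other than $\kappa$ and $f$. We write $q(\Phi)$ for the number of switches in $P$ that are not isolated.
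\end{df}

\begin{df}[Sensitivity in a frame]
For $v\in\{0,1\}$, the event $\Sens_v(F,\Phi)$ says that
\begin{itemize}
\item $F[w\cdot y]=v$ for every assignment $y$ of settings to $P$, and
\item at least $\Lambda$ switches $e\in\mc E$ are \emph{pivotal}, meaning that $F[w\cdot y\cdot e^a]\ne v$ for some $y$ and $a$.
\end{itemize}
The value $v$ is \emph{admissible} unless $P\ne\emptyset$ and $v$ is the controlling value of the top gate of $F$.
\end{df}

A literal reads only one layer, so it has at most one pivotal switch. For a literal, $\Sens_v$ is therefore empty.

\section{Tradeoff for frames}\label{sec:frames}

\subsection{Statement}

For a small absolute constant $\gamma>0$, fixed in \S\ref{sec:parameters}, let
\[
\phi_r(\Lambda)=r(\gamma\Lambda^{1/r}-1).
\]

\begin{thm}\label{thm:frames}
Let $1\le r\le d$, and let $F$ be an alternating formula of depth at most $r$ and size $S\le n^k$. For every frame $\Phi=(w,P,\mc E,\Lambda)$ and admissible value $v$,
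\[
\Pr[\Sens_v(F,\Phi)]\le S\cdot M^{q(\Phi)}\cdot m^{-\phi_r(\Lambda)}.
\]
\end{thm}

Here is the idea. Suppose that $F$ is a disjunction with value $0$, and surround the endpoints of $\tau$ pivotal switches by short switches. Each pivotal switch turns on some child of $F$. If such a child reacts to many of the possible short switches, induction applies to it. Otherwise Lemma~\ref{la:hiding} gains a factor $m^{-\Omega(\tau)}$, and we repeat with $\tau$ doubled and a lower threshold for ``many''. When a child finally reacts, the gain from the preceding stage multiplies the inductive bound for that child.

\subsection{Numerical inequality for the induction}

\begin{la}\label{la:numerical}
Let $r\ge2$, $t=\Lambda^{1/r}$ and $\rho>0$. If $L\ge\rho t^{r-1}$, then
$\phi_{r-1}(L)\ge\phi_r(\Lambda)+1+\gamma t(\ln\rho-1)$.
\end{la}

\begin{proof}
We have $(r-1)L^{1/(r-1)}\ge(r-1)t\rho^{1/(r-1)}\ge(r-1)t+t\ln\rho$. Multiply by $\gamma$ and subtract $r-1$.
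\end{proof}

\section{Two lemmas on random placements}\label{sec:lemmas}

\subsection{Rewiring unrevealed lanes}

A small formula is unlikely to notice a rewiring of lanes whose placements it does not know.

\begin{la}\label{la:floating}
Let $V_0,V_1,\dots,V_b$ be disjoint sets of lanes of a wiring $w$, where $b\le k$, $|V_0|\le n/4$, and $|V_i|\le m+2$ for $i\ge1$. Let $w^{(i)}$ be a rewiring of $V_i$. Suppose that $H$ is a small formula determined by the placements of $V_0$, and that $\mc F$ is an event determined by these placements and $w^\omega$. Then
\[
\Pr\big[\mc F\text{ and }H[w^{(i)}]\ne H[w]\text{ for all }1\le i\le b\big]\le n^{-b/2}\Pr[\mc F]+n^{-4k}.
\]
\end{la}

\begin{proof}
Let $Z$ consist of $w^\omega$ and the placements of $V_0$, and put $p_i(Z)=\Pr[H[w^{(i)}]\ne H[w]\mid Z]$.

Fix $i$. Choose $N=\lfloor n/(2m+4)\rfloor$ disjoint sets of $|V_i|$ lanes of $w$ outside $V_0$, and copy the rewiring $w^{(i)}$ onto each set. For $\xi\in\{0,1\}^N$, let $w(\xi)$ perform the copies indicated by $\xi$. With $\omega$ fixed, each input variable depends on at most one bit of $\xi$. Hence $\xi\mapsto H[w(\xi)]$ is computed by a small formula.

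Take $\xi$ uniform and independent of $\omega$. Let $X$ count the sensitive coordinates of this formula at which $\xi$ is $0$, and let $Z'$ consist of $w(\xi)^\omega$ and the placements of $V_0$. For every fixed $\xi$, the lanes of $V_0$ and of the unperformed copies are lanes of $w(\xi)$. By Observation~\ref{obs:uniform}, $Z'$ is independent of $\xi$, it is distributed as $Z$, and
\[
\tfrac12Np_i(Z')=\Ex[X\mid Z']\le n^{1/10}+N\Pr[X\ge n^{1/10}\mid Z'].
\]
By Lemma~\ref{la:tail} and Markov's inequality, the last term exceeds $1$ with probability at most $Nn^{-6k}$. So, outside an event of probability at most $kNn^{-6k}\le n^{-4k}$, we have $p_i(Z)\le\frac12n^{-1/2}$ for every $i$.

Condition on such a $Z$, which determines $\mc F$, and place $V_1,\dots,V_b$ in turn. The earlier placements condition that of $V_i$ only to avoid at most $k(m+2)$ lanes, an event of probability at least $1/2$. The event $H[w^{(i)}]\ne H[w]$ thus has conditional probability at most $2p_i(Z)\le n^{-1/2}$. Multiplying these bounds proves the lemma.
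\end{proof}

\subsection{The hiding lemma}

For this subsection, fix the following data:
\begin{itemize}
\item a wiring $w$;
\item a set $\Sigma$ of $\tau\le k$ switches not set in $w$, with distinct endpoints, where $\tau$ is a positive multiple of $4$;
\item a set $D$ of at most $2\tau$ switches with pairwise disjoint spans. Each span contains exactly one endpoint from $\Sigma$, in its interior, and contains no endpoint of a switch set in $w$.
\end{itemize}
A switch is \emph{external} if neither endpoint lies in a span of $D$, and \emph{covered} if both do.

Let $H$ be a small formula determined by the placements of the ports of external switches. Let $\mc G$ be the event that
\begin{enumerate}[\quad(G1)]
\item $H[w]=0$, and
\item at least $\tau/2$ covered switches $e\in\Sigma$ have a setting $a$ such that $H[w\cdot e^a\cdot\sigma]=1$ for every selection $\sigma$ on $D$.
\end{enumerate}

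\begin{la}[Hiding lemma]\label{la:hiding}
If an event $\mc F$ is determined by $(w\cdot D^{\hid})^\omega$ and the placements of the ports of external switches, then
\[
\Pr[\mc F\cap\mc G]\le m^{-\tau/5}\Pr[\mc F]+n^{-3k}.
\]
\end{la}

\begin{proof}
Put $\bar w=w\cdot D^{\hid}$. For $f\in D$ and $u\in U_f\cup\{0\}$, let $\lambda_{f,u}$ be the lane of $\bar w$ with label $u$ inside $f$. If $u\ne0$, this lane has label $u$ throughout. The lane $\lambda_{f,0}$ has label $z_f$ at all levels not inside $f$. These \emph{candidate lanes} are therefore distinct and contain no port of an external switch.

For a selection $\sigma$, the wiring $w\cdot\sigma$ arises from $\bar w$ as follows: inside each $f$, exchange the segment of $\lambda_{f,\sigma_f}$ with the segment labeled $z_f$.

Reveal $\bar w^\omega$, the placements of all non-candidate lanes, and, for each $f$, the \emph{unordered set} of placements of its $m$ candidate lanes. This determines $\mc F$ and $H$. Any choice of one placed lane from each set defines an input, by performing the exchanges just described. Take the first choice, in a fixed order, whose input $H$ rejects. On $\mc G$ there is such a choice, because the lanes $\lambda_{f,0}$ yield $w^\omega$. Let $\sigma^*$ be the selection that corresponds to this choice under $\omega$. Thus $H[w\cdot\sigma^*]=0$.

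\medskip\noindent\emph{Case 1: $\sigma^*$ has at least $\tau/4$ zero entries.}
The chosen placed lanes are determined by the revealed information. By Observation~\ref{obs:uniform}, their labels $\sigma_f^*$ are still independent and uniform in $U_f\cup\{0\}$. This case therefore contributes at most $4^\tau m^{-\tau/4}\Pr[\mc F]$.

\medskip\noindent\emph{Case 2: $\sigma^*$ has fewer than $\tau/4$ zero entries.}
By (G2), there are a selection $\sigma$ and $\tau/4$ covered switches $e\in\Sigma$, with settings $a_e$, such that for each of them
\begin{itemize}
\item $\sigma$ is nonzero on the two switches $f,f'\in D$ surrounding the endpoints of $e$, and
\item $H[w\cdot\sigma\cdot e^{a_e}]\ne H[w\cdot\sigma]$.
\end{itemize}
There are at most $m^{2\tau}2^\tau M^{\tau/4}\le m^{3\tau}$ ways to fix $\sigma$, the switches and the settings.

Fix them. Let $V_e$ consist of $\lambda_{f,0}$, $\lambda_{f',0}$ and the $m$ lanes carrying the private labels of $e$. Since $\sigma_f,\sigma_{f'}\ne0$, these are lanes of $w\cdot\sigma$ as well as of $\bar w$. The sets $V_e$ are disjoint, and setting $e$ rewires $V_e$.

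Let $V_0$ contain the remaining lanes of $w\cdot\sigma$ with reserved labels. Then $\bar w$ is a rewiring of $V_0$, and all ports of external switches lie on $V_0$. So Lemma~\ref{la:floating} applies at $w\cdot\sigma$. This case contributes at most $m^{3\tau}(n^{-\tau/8}\Pr[\mc F]+n^{-4k})$.

\medskip
Finally, $4^\tau m^{-\tau/4}+m^{3\tau}n^{-\tau/8}\le m^{-\tau/5}$ and $m^{3\tau}\le n^k$.
\end{proof}

\section{Proof of Theorem \ref{thm:frames}}\label{sec:proof}

We use induction on $r$. Write $\phi=\phi_r(\Lambda)$, $q=q(\Phi)$, $t=\Lambda^{1/r}$ and $s=\gamma t$. The bound is trivial if $s\le1$, if $|\mc E|<\Lambda$, or if $F$ is a literal, so we exclude these cases. In particular, $\Lambda\le k$.

Negating $F$ and $v$ if necessary, assume that $F=\bigvee_TT$. Each child $T$ is a literal or a conjunction, and their sizes $S_T$ sum to $S$. When $r=1$, all children are literals. Every event to which we apply the induction hypothesis is then empty, so the argument also proves the base case.

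If $v=1$, admissibility gives $P=\emptyset$. On $\Sens_1(F,\Phi)$, any child with $T[w]=1$ satisfies $\Sens_1(T,\Phi)$. Lemma~\ref{la:numerical} with $\rho=t$ gives $\phi_{r-1}(\Lambda)\ge\phi$, and a union bound finishes this case. From now on $v=0$.

\subsection{Parameters}\label{sec:parameters}

Let $J$ be least with $2^{J-1}\ge10r$. For each \emph{stage} $j=1,\dots,J$, put
\[
\tau_j=100\lceil s\rceil2^{j-1},\qquad
L_j=2+\lceil\exp(401-2^j)\,t^{r-1}\rceil,\qquad
\ell_j=40000\cdot2^jL_j,\qquad
\delta_j=\frac{2^{-j}}{200}.
\]
We have $2\tau_1\le400s$ and $\tau_j/40\ge2^js$. For $r\ge2$, Lemma~\ref{la:numerical} therefore gives
\begin{equation}\label{eq:potential}
\phi_{r-1}(L_j)\ge\phi+1+2\tau_1-\tau_j/40.
\end{equation}

Since $t>1/\gamma\ge4$, we have $4^J\le1600r^2\le1600t^{r-1}$. Also, the series $\sum_j4^j\exp(-2^j)$ converges. Hence $\sum_j\tau_j\ell_j=O(st^{r-1})=O(\gamma\Lambda)$, with an absolute implied constant. Fix $\gamma$ so small that
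\begin{equation}\label{eq:room}
\sum_{j=1}^J\tau_j\ell_j\le\Lambda/100.
\end{equation}
We will also use $10r\tau_1\le\tau_J\le20r\tau_1$ and $\phi\le\tau_J\le k$.

\subsection{Plans and patterns}

A \emph{plan} is a sequence of disjoint sets $\Sigma_1,\dots,\Sigma_J\subseteq\mc E$ with $|\Sigma_j|=\tau_j$, subject to a spacing condition. Call the members of $\Sigma_j$ the \emph{sites} of stage $j$, and call their endpoints its \emph{centers}. The \emph{neighborhood} of a center $l$ of stage $j$ is $[l-5\ell_j,l+5\ell_j]$. The condition is that all neighborhoods, over all stages, are pairwise disjoint.

\begin{la}\label{la:plan}
Any $\Lambda$ switches of $\mc E$ contain a plan.
\end{la}

\begin{proof}
Choose sites greedily, taking the stages in decreasing order of $\ell_j$. Endpoints in $\mc E$ are distinct, so a site of stage $j$ rules out at most $2(20\ell_j+1)\le50\ell_j$ switches. By \eqref{eq:room}, at most $\Lambda/2$ switches are ever ruled out. The two neighborhoods of a single site are disjoint by Definition~\ref{df:frame}(ii), since $10\ell_j<\Lambda$.
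\end{proof}

By Definition~\ref{df:frame}(ii), neighborhoods contain no endpoint from $A\cup P$. They are also disjoint from the span of any switch $\kappa$ that isolates a member of $P$, because that span contains no center.

Fix a plan. A center $l$ of stage $j$ has two \emph{zones}, each consisting of $\ell_j$ switches:
\[
\text{inner: }\{(l-i,l+i):\ell_j<i\le2\ell_j\},\qquad
\text{outer: }\{(l-i,l+i):3\ell_j<i\le4\ell_j\}.
\]
A \emph{partial inner pattern} of stage $j$ chooses one switch from the inner zone of each of some of its centers. It is an \emph{inner pattern} if it omits exactly $\tau_j/100$ of the $2\tau_j$ centers. The switches in the inner zones of its unused centers are \emph{available}. The same definitions apply to outer zones.

A uniform pattern can be generated one switch at a time, each chosen uniformly from those available.

\begin{la}\label{la:race}
In this process, suppose that at each step fewer than $L_j$ available switches are declared bad, depending on the earlier choices. Then a bad switch is chosen with probability at most $\delta_j$.
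\end{la}

\begin{proof}
There are at most $2\tau_j$ steps, each with at least $\ell_j\tau_j/100$ available switches. The probability is thus at most $200L_j/\ell_j=\delta_j$.
\end{proof}

\subsection{Robust versions of $F$}\label{sec:robust}

For a child $T$ and a stage $j$, define
\[
\psi_{T,j}(x)=\mathop{\mathrm{AMaj}}_{D_1,\dots,D_{j-1},K}
T\big(x\cdot D_1^{\hid}\cdots D_{j-1}^{\hid}\cdot K^{\hid}\big),
\qquad
H_j(x)=\bigvee_T\bigvee_y\psi_{T,j}(x\cdot y).
\]
Here $D_i$ ranges over the inner patterns of stage $i$, $K$ over the outer patterns of stage $j$, and $y$ over the assignments of settings to $P$. The approximate majority has at most $k^{4\tau_J}$ inputs, so these formulas are small.

Let $D$ be an inner pattern of stage $j$. Every switch used in defining $H_j$ is external to $D$, so Lemma~\ref{la:hiding} applies to $w,\Sigma_j,D,H_j$. Denote its event $\mc G$ by $\mc G_j(D)$.

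\subsection{Exceptions}

A \emph{start} is a wiring $W=w\cdot y$ or $W=w\cdot e^a\cdot y$, where $y$ assigns settings to $P$ and $e$ is a site. Let $b(y)$ count the isolated switches that $y$ does not set to the identity. The start is \emph{tight for $T$} if, for some $\psi\in\{T,\psi_{T,1},\dots,\psi_{T,J}\}$, resetting any one of these $b(y)$ switches to the identity changes $\psi[W]$.

Consider a stage $j$, inner patterns $D_1,\dots,D_{j-1}$ of the earlier stages, and a start $W$ whose site, if it has one, belongs to stage $j$ or later. Put
\[
W_j=W\cdot D_1^{\hid}\cdots D_{j-1}^{\hid}.
\]
There are three kinds of \emph{child frame} at stage $j$:
\begin{enumerate}[\quad(a)]
\item $(W_j\cdot D^{\hid},\,\emptyset,\,\mc E',\,L_j)$, where $D$ is a partial inner pattern and $\mc E'$ is its set of available switches;
\item $(W_j\cdot K^{\hid},\,\emptyset,\,\mc E',\,L_j)$, where $K$ is a partial outer pattern and $\mc E'$ is its set of available switches;
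\item $(W_j\cdot K^{\hid},\,D,\,\mc E',\,L_j)$, where $K$ is an outer pattern, $D$ is a partial inner pattern, and $\mc E'$ is the set of switches available to $D$.
\end{enumerate}

These are frames. Indeed, $L_j\le\ell_j$, and an endpoint of a zone switch is more than $\ell_j$ away from its center, from the endpoints in the other zone of that center, and from every layer outside the neighborhood.

In (c), a switch of $D$ is isolated by the switch of $K$ at the same center, unless $K$ omits that center or it is an endpoint of the site of $W$. So every child frame $\Phi'$ satisfies
\begin{equation}\label{eq:tied}
q(\Phi')\le\tau_j/100+2.
\end{equation}

An \emph{exception} consists of a plan, a child $T$, all the data defining a child frame $\Phi'$, and a value $v'$. For kind (c) we require $v'=1$, so $v'$ is always admissible for $T$. The exception \emph{occurs} if all of the following hold:
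\begin{itemize}
\item $\Sens_{v'}(T,\Phi')$;
\item $W$ is tight for $T$;
\item $\mc G_{j-1}(D_{j-1})$, if $j\ge2$.
\end{itemize}

\begin{la}\label{la:rare}
Some exception occurs with probability at most $2SM^qm^{-\phi-1}$.
\end{la}

\begin{proof}
Fix an exception, and put $\mc F=\Sens_{v'}(T,\Phi')$ and $b=b(y)$. We bound the probability that it occurs in two ways.

First suppose $j\ge2$. Every wiring inspected by $\mc F$ is obtained from $w\cdot D_{j-1}^{\hid}$ by setting switches external to $D_{j-1}$. Lemma~\ref{la:hiding} applies, with $\tau_{j-1}/5=\tau_j/10$. So the exception has probability at most
\begin{equation}\label{eq:first}
m^{(\tau_1-\tau_j)/10}\Pr[\mc F]+n^{-3k}.
\end{equation}
This bound holds trivially when $j=1$.

Second, consider one of the $b$ switches $f$ counted by $b(y)$, and let $\kappa$ isolate it. Take the vertices with a label private to $f$, those with label $0$ inside $\kappa$, and those with label $z_\kappa$ not inside $\kappa$. They form a set $V_f$ of $m+1$ lanes of $W$, and resetting $f$ rewires $V_f$.

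These sets are disjoint and contain no port of a zone switch. Let $V_0$ contain the remaining lanes of $W$ with reserved labels. Each formula $\psi$ in the definition of tightness is determined by the placements of $V_0$, and $\mc F$ is determined by these placements and $W^\omega$. Applying Lemma~\ref{la:floating} to each $\psi$ gives the bound
\begin{equation}\label{eq:second}
(J+1)n^{-b/2}\Pr[\mc F]+n^{-3k}.
\end{equation}

The smaller of two numbers is at most their geometric mean. By \eqref{eq:tied}, \eqref{eq:first}, \eqref{eq:second} and the induction hypothesis, the exception has probability at most
\[
(J+1)\,n^{-b/4}\,m^{(\tau_1-\tau_j)/20}\,S_T\,M^{\tau_j/100+2}\,m^{-\phi_{r-1}(L_j)}+n^{-3k}.
\]

It remains to sum. For the assignments $y$,
\[
\sum_yn^{-b(y)/4}\le M^q(1+Mn^{-1/4})^k\le2M^q.
\]
There are at most $k^{2\tau_J}$ plans, and at most $k^{6\tau_J}$ choices of the patterns and partial patterns. The stage, kind, value, site and setting, together with the factor $J+1$, contribute at most $k^{\tau_J}M$. The product of these three counts is at most
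\[
k^{9\tau_J}M\le k^{180r\tau_1}M\le m^{\tau_1}M.
\]
Using $M\le m^2$, $\tau_1\ge100$ and \eqref{eq:potential}, the main terms for one child sum to at most
\[
S_TM^q\max_jm^{\,2\tau_1-\tau_j/40-\phi_{r-1}(L_j)}\le S_TM^qm^{-\phi-1}.
\]
Each child has at most $m^{\tau_1}M^{k+1}\le n^k$ exceptions. The additive errors thus total at most $Sn^{-2k}\le Sm^{-\phi-1}$.
\end{proof}

\subsection{In the absence of exceptions}

In the next lemma $\omega$ is fixed, and probabilities refer only to the choice of patterns.

\begin{la}\label{la:good}
Suppose that $\Sens_0(F,\Phi)$ holds and no exception occurs. Fix a plan consisting of pivotal switches. For every stage $j$, a uniform inner pattern $D$ of that stage satisfies $\mc G_j(D)$ with probability at least $1-24\delta_j$.
\end{la}

\begin{proof}
We use induction on $j$. Let $W$ be a start that is tight for a child $T$, with no site or a site of stage $j$. Choose $D_1,\dots,D_{j-1},K$ uniformly and independently. Call this tuple \emph{faithful} if $\mc G_i(D_i)$ holds for every $i<j$ and
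\[
T[W_j\cdot K^{\hid}]=T[W].
\]
We first show that
\begin{equation}\label{eq:faithful}
\Pr[\text{the tuple is faithful}]\ge7/8.
\end{equation}

Expose the patterns in order. Suppose that, on reaching stage $i<j$, all earlier events $\mc G_{i'}(D_{i'})$ hold and $T[W_i]=T[W]$. Generate $D_i$ one switch at a time. While the value of $T$ remains unchanged, fewer than $L_i$ available switches would change it when hidden, since otherwise an exception of kind (a) would occur. By Lemma~\ref{la:race}, the value changes with probability at most $\delta_i$. By induction, $\mc G_i(D_i)$ fails with probability at most $24\delta_i$.

The same argument with kind (b) shows that hiding $K$ changes the value with probability at most $\delta_j$. The total is at most $25\sum_i\delta_i\le1/8$, which proves \eqref{eq:faithful}.

\medskip\noindent\emph{Condition (G1).}
Suppose that $H_j[w]=1$. Choose $T$ and $y$ with $\psi_{T,j}[w\cdot y]=1$ and $b(y)$ minimal. Then $W=w\cdot y$ is tight for $T$. Since $F[W]=0$, we have $T[W]=0$. By \eqref{eq:faithful}, at least $7/8$ of the inputs to the approximate majority defining $\psi_{T,j}[W]$ are $0$. This is a contradiction.

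\medskip\noindent\emph{Condition (G2).}
Let $e\in\Sigma_j$. Since $e$ is pivotal, some child $T$ has $T[w\cdot e^a\cdot y]=1$ for some $a$ and $y$. Choose these with $b(y)$ minimal. Then $W=w\cdot e^a\cdot y$ is tight for $T$.

Fix a faithful tuple and generate $D$ one switch at a time. We try to maintain the property
\begin{equation}\label{eq:box}
T[W_j\cdot K^{\hid}\cdot\sigma]=1\quad\text{for every assignment $\sigma$ of settings to $D$.}
\end{equation}
It holds when $D$ is empty. While it holds, fewer than $L_j$ available switches would destroy it, since otherwise an exception of kind (c) would occur. So it fails for the final $D$ with probability at most $\delta_j$.

Let $\beta_e(D)$ be the fraction of all tuples that are faithful and violate \eqref{eq:box}. We have shown that $\Ex\,\beta_e(D)\le\delta_j$. If $\beta_e(D)\le1/6$, then \eqref{eq:box} holds for at least $7/8-1/6>2/3$ of the tuples. In that case $\psi_{T,j}[W\cdot\sigma]=1$, and hence $H_j[w\cdot e^a\cdot\sigma]=1$, for every selection $\sigma$ on $D$.

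By Markov's inequality, $\Pr[\beta_e(D)>1/6]\le6\delta_j$. A second application shows that, with probability at least $1-24\delta_j$, at most $\tau_j/4$ sites have $\beta_e(D)>1/6$. At most $\tau_j/100$ sites are not covered by $D$. The remaining sites number more than $\tau_j/2$, which gives (G2).
\end{proof}

\subsection{Completing the induction}

By Lemmas~\ref{la:plan} and~\ref{la:good}, the event $\Sens_0(F,\Phi)$ implies that some exception occurs or that $\mc G_J(D)$ holds for some plan and some $D$.

There are at most $m^{\tau_1}$ choices of a plan and $D$. Moreover, $\tau_J/5\ge2r\tau_1\ge\tau_1+\phi+1$. Apply Lemma~\ref{la:hiding} with $\mc F$ the whole probability space. The second alternative then has probability at most
\[
m^{\tau_1}(m^{-\tau_J/5}+n^{-3k})\le2m^{-\phi-1}.
\]
Together with Lemma~\ref{la:rare}, this gives
\[
\Pr[\Sens_0(F,\Phi)]\le4SM^qm^{-\phi-1}\le SM^qm^{-\phi}.
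\]
Theorem~\ref{thm:frames} is proved. \qed

\section{Tradeoff for $\AC$ formulas}\label{sec:formulas}

\subsection{Proof of Theorem \ref{thm:main}}

Take $c>0$ sufficiently small. We may assume that $ck^{1/d}>2$, since otherwise the bound is at most $1$. Then $k$ and $n$ are large. Put $n'=\lfloor n/2\rfloor$ and $k'=\lfloor k/2\rfloor$. Proviso~\ref{proviso} holds for $n',k',d$, and we use the preceding sections with these parameters.

Let $F$ solve $\PMM_{n,k}$ with depth $d+1$ and size $S$. We may assume that $S\le(n')^{k'}$, since $dk^{1/d}\le k$ and larger formulas already satisfy the bound.

\paragraph{A function that notices switches.}
For $x\in S_{n'}^{k'}$, follow the lane starting at vertex $0$, and let $\mathrm{par}(x)$ be the parity of the sum of its vertex names at levels $1,\dots,k'$. Consider the following $2k'$ permutations of $\{0,\dots,n'-1\}\times\{0,1\}$, in order:
\begin{align*}
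(u,\beta)&\mapsto(x_l(u),\ \beta+x_l(u)\bmod2)&&\text{for }l=1,\dots,k',\\
(u,\beta)&\mapsto(x_l^{-1}(u),\ \beta)&&\text{for }l=k',\dots,1.
\end{align*}
Their product fixes $(0,0)$ exactly when $\mathrm{par}(x)=0$. Each entry of their matrices is a constant or a variable of $x$.

Pad with a fixed point and an identity matrix if necessary, and substitute into $F$. This yields an alternating formula $G$ for $1-\mathrm{par}$, of depth at most $d+1$ and size at most $S$. It is not a literal. Let $v$ be the controlling value of its top gate.

\paragraph{The initial frame.}
Let $w$ be the identity wiring, and put
\[
\Lambda=\lfloor k'/5\rfloor\ge k/20,\qquad
\mc E=\{(\Lambda+i,\,3\Lambda+i):1\le i\le\Lambda\},\qquad
\Phi=(w,\emptyset,\mc E,\Lambda).
\]
Condition on $\omega_0(0)=0$, an event of probability $1/n'$. Then $G[w]=v$ with probability at least $1/3$, as one sees by exposing $\omega_{k'}(0)$ last.

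For $e=(l,l')\in\mc E$, selecting $u\in U_e$ replaces the summands $\omega_i(0)$ by $\omega_i(u)$ at the levels $i$ inside $e$. Expose all levels except $l$, then $\omega_l(0)$, and then the values $\omega_l(u)$ one at a time. Each selection leaves the parity unchanged with conditional probability at most $2/3$. So some switch of $\mc E$ has no parity-changing selection with probability at most $k(2/3)^{m-1}\le1/12$. It follows that
\[
\Pr[\Sens_v(G,\Phi)]\ge\frac1{4n'}.
\]

\paragraph{Passing to a child.}
Since $v$ is controlling, $\Sens_v(G,\Phi)$ implies $\Sens_v(T,\Phi)$ for some child $T$ of $G$. The children have depth at most $d$, and $v$ is admissible for them because $P=\emptyset$. Theorem~\ref{thm:frames} gives
\[
\frac1{4n'}\le S\,m^{-\phi_d(\Lambda)}.
\]
Using $n^{1/200}\le m\le n^{1/50}$ and $\Lambda^{1/d}\ge k^{1/d}/20$, we conclude that
\[
S\ \ge\ \frac{n^{\gamma dk^{1/d}/4000-d/50}}{2n}\ \ge\ n^{d(ck^{1/d}-2)},
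\]
provided that $c\le\gamma/4000$. \qed

\subsection{Proof of Corollary \ref{cor:main}}

For the upper bounds, pad the input to $\lceil k^{1/d}\rceil^d$ matrices and apply Proposition~\ref{prop:upper}.

In range (I), we have $k^{1/d}\ge2^{1/c}\ge4/c$ because $c$ is small. Theorem~\ref{thm:main} then gives size at least $n^{cdk^{1/d}/2}$.

In range (II), the inequality $(k\log n)^d\le n^c$ holds for all large $n$. If $d\le c\log k$, we are in range (I). Otherwise $dk^{1/d}\le2^{1/c}\log k$, and Theorem~\ref{thm:old}(a) gives the required bound. \qed

\begin{thebibliography}{99}\small

\bibitem{Ajt83} M. Ajtai. $\Sigma^1_1$-formulae on finite structures. \emph{Annals of Pure and Applied Logic} 24, 1983.

\bibitem{BIP98} P. Beame, R. Impagliazzo and T. Pitassi. Improved depth lower bounds for small distance connectivity. \emph{Computational Complexity} 7, 1998.

\bibitem{COST16} X. Chen, I. C. Oliveira, R. A. Servedio and L.-Y. Tan. Near-optimal small-depth lower bounds for small distance connectivity. \emph{STOC}, 2016. arXiv:1509.07476.

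\bibitem{CM87} S. A. Cook and P. McKenzie. Problems complete for deterministic logarithmic space. \emph{Journal of Algorithms} 8, 1987.

\bibitem{DR26} J. D\"orfler and A. Rogovskyy. A width hierarchy of monotone algebraic branching programs. arXiv:2611.06608, 2026.

\bibitem{Has86} J. H{\aa}stad. Almost optimal lower bounds for small depth circuits. \emph{STOC}, 1986.

\bibitem{HJP95} J. H{\aa}stad, S. Jukna and P. Pudl\'ak. Top-down lower bounds for depth-three circuits. \emph{Computational Complexity} 5, 1995.

\bibitem{HR23} W. He and B. Rossman. Symmetric formulas for products of permutations. \emph{ITCS}, 2023. arXiv:2211.15520.

\bibitem{Kor26} O. Korten. Top-down lower bounds for all depths. arXiv:2609.38677, 2026.

\bibitem{LMN93} N. Linial, Y. Mansour and N. Nisan. Constant depth circuits, Fourier transform, and learnability. \emph{Journal of the ACM} 40, 1993.

\bibitem{MW19} O. Meir and A. Wigderson. Prediction from partial information and hindsight, with application to circuit lower bounds. \emph{Computational Complexity} 28, 2019.

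\bibitem{PPZ99} R. Paturi, P. Pudl\'ak and F. Zane. Satisfiability coding lemma. \emph{Chicago Journal of Theoretical Computer Science}, 1999.

\bibitem{Ros08} B. Rossman. On the constant-depth complexity of $k$-clique. \emph{STOC}, 2008.

\bibitem{Ros18a} B. Rossman. Formulas versus circuits for small distance connectivity. \emph{SIAM Journal on Computing} 47, 2018. arXiv:1312.0355.

\bibitem{Ros18b} B. Rossman. The average sensitivity of bounded-depth formulas. \emph{Computational Complexity} 27, 2018.

\bibitem{Ros24} B. Rossman. Formula size-depth tradeoffs for iterated sub-permutation matrix multiplication. \emph{STOC}, 2024. arXiv:2406.16015.

\end{thebibliography}

\end{document}
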